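\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{Ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Ex}[thm]{Example}

\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}

\begin{document}

\title[Anisotropic parabolic equations with discontinuous in time exponents]{Continuity of solutions to anisotropic parabolic equations with discontinuous in time exponents}
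\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded weak solutions to parabolic equations with measurable coefficients and growth governed by the $N$-function $\sum_i|\xi_i|^{p_i(t,x)}$. The vector of exponents is log-H\"older continuous in space, only measurable in time, and takes values in a given compact set. We determine exactly for which sets all solutions are continuous, and we show that they are then H\"older continuous. Jumps in time which preserve the ratios of the exponents do no harm, while switching between any two non-proportional vectors can create a discontinuity. For constant exponents, the result settles the De Giorgi--Nash problem for the anisotropic parabolic $p$-Laplace equation: unless all $p_i$ coincide, continuity holds if and only if $p=\min_i p_i$ satisfies $p\ge2$ and $1/p+\sum_{p_i>p}1/p_i\le1$.
\end{abstract}

\maketitle

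\section{Introduction}

\subsection{Regularity for PDEs in Musielak--Orlicz spaces}
We are concerned with bounded weak solutions to
\begin{equation}\label{eq:main}
u_t=\DIV A(t,x,\nabla u)+f\quad\mbox{in }\Omega_T=(0,T)\times\Omega,
\end{equation}
where $\Omega\subset\R^d$, $d\ge2$, is a bounded domain and $f$ is bounded. The operator $A$ is merely measurable in $(t,x)$, and its growth is described by the anisotropic $N$-function
\begin{equation}\label{eq:M}
M(t,x,\xi)=\sum_{i=1}^d|\xi_i|^{p_i(t,x)} .
\end{equation}
The model problem is
\begin{equation}\label{eq:model}
u_t=\sum_{i=1}^d\partial_i\big(a_i(t,x)\,|\partial_iu|^{p_i(t,x)-2}\partial_iu\big),\qquad \Lambda^{-1}\le a_i\le\Lambda .
\end{equation}
Bul\'i\v{c}ek, Gwiazda and Skrzeczkowski \cite{BGS} discovered that the existence theory for \eqref{eq:main} does not need the continuity of $M$ in time, which had been assumed before, see \cite{CGZ}. For \eqref{eq:M} it is enough that the exponents are log-H\"older continuous in $x$, uniformly in $t$. This is the natural setting for materials whose response is switched by an external field, see also \cite{BGSW}. The next basic question is whether solutions are continuous, that is, whether the theorem of De Giorgi and Nash \cite{DG,Nash} survives in this setting.\\

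\noindent For one constant exponent $p$, H\"older continuity is due to DiBenedetto ($p>2$) and to Chen and DiBenedetto ($p<2$), see \cite{DB,DGV}. It was extended to exponents $p(t,x)$ which are log-H\"older continuous in both variables \cite{AZ}, to autonomous Orlicz growth of degenerate or of singular type \cite{HL}, and to degenerate double phase equations with a H\"older continuous weight \cite{KMS}. In these works the $N$-function is isotropic and continuous in time.\\

\noindent Much less is known in the anisotropic case, even for constant exponents. Solutions can be unbounded \cite{Gia,Mar}, so one asks about the bounded ones. For elliptic equations with measurable coefficients, H\"older continuity was obtained when the exponents are close to each other in terms of the structure constants \cite{DGV2}, and for two groups of variables when the operator is the Laplacian in one of them \cite{LS,CSV}. In \cite{CSV} the general problem is described as open for more than fifty years. For \eqref{eq:model} with $a_i\equiv1$, Ciani, Mosconi and Vespri \cite{CMV} proved a Harnack inequality and H\"older continuity when $2<p_i<\bar p\,(1+1/d)$ and $\bar p<d$, where $\bar p$ is the harmonic mean. Their proof compares with a Barenblatt solution, which is not available for rough coefficients. For general exponents, continuity of bounded solutions is recorded as unknown in \cite{CGS}, even for $a_i\equiv 1$.\\

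\noindent In this paper we answer the question for the $N$-functions \eqref{eq:M}. Given a compact set $\PP$ in which the vector $(p_1,\dots,p_d)$ takes its values, we find a necessary and sufficient condition on $\PP$ for the continuity of all bounded solutions (Theorem \ref{thm:char}). The main points are the following.
\begin{itemize}
\item Unlike existence, regularity does feel the discontinuity in time. Switching between two non-proportional vectors of exponents produces a discontinuous solution. This happens however large and however close the two vectors are, and with coefficients arbitrarily close to $1$.
\item If the ratios of the exponents are fixed, no regularity in time is needed. The difficulty is that each level of the solution has its own intrinsic time, and these times need not be comparable, so the usual summation of energy estimates over levels fails.
\item For constant exponents there is a purely parabolic threshold at $\min_i p_i=2$. Below it, any anisotropy allows a discontinuity to form in finite time, even if $\sum_i1/p_i<1$, when every function of finite energy is continuous in space.
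\end{itemize}

\noindent Several tools come from elsewhere. The energy equality is obtained by mollification in space only, as in \cite{BGS}. We use De Giorgi's iteration and DiBenedetto's intrinsic scaling. The moving level in Section \ref{sec:iso} is a version of the exponential change of variables from \cite{DGV}; we keep the zero order term which it produces and exploit it in the manner of Modica and Mortola \cite{MM}. Lemma \ref{lem:thin} is a relative of the criteria for constancy of integer valued functions in \cite{Bre}. Lemma \ref{lem:lam} is an elementary instance of convex integration, cf. \cite{MS,MRS}. Pairing a function of an angle with a solenoidal field, as in Section \ref{sec:stat}, goes back to Zhikov \cite{Zhi}.

\subsection{Setting and notation}
Let $\PP\subset(1,\infty)^d$ be nonempty and compact, and let $p_+$ be the largest coordinate of its elements. We write $r'=r/(r-1)$ and $K_r=(-r,r)^d$. The symbol $\osc$ denotes the essential oscillation.

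\begin{Ass}[Assumptions on the exponents]\label{ass:p}
The map $\bp=(p_1,\dots,p_d):\Omega_T\to\PP$ is measurable and, for some $L\geq 1$,
$$
|\bp(t,x)-\bp(t,y)|\le\frac{L}{\log(e+1/|x-y|)}\qquad\mbox{for all }t\in(0,T)\mbox{ and } x\ne y\mbox{ in }\Omega .
$$
\end{Ass}

\noindent For $\xi,\sigma\in\R^d$ we put
$$
\EE(\xi,\sigma)=\sum_{i=1}^d\big(|\xi_i|^{p_i}+|\sigma_i|^{p_i'}\big),\qquad p_i=p_i(t,x).
$$
This quantity is comparable with $M(t,x,\xi)+M^*(t,x,\sigma)$, where $M^*$ is the convex conjugate of $M$.

\begin{Ass}[Assumptions on $A$ and $f$]\label{ass:A}
The map $A:\Omega_T\times\R^d\to\R^d$ is a Carath\'eodory function, $|f|\le L$, and for a.e. $(t,x)$ and all $\xi$
\begin{equation}\label{eq:structure}
\EE\big(\xi,A(t,x,\xi)\big)\le L\,\big(A(t,x,\xi)\cdot\xi+1\big).
\end{equation}
\end{Ass}

\noindent This is the growth and coercivity condition of \cite{BGS}, and it holds for \eqref{eq:model}. Monotonicity of $A$ is not assumed.

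\begin{Def}[Bounded weak solution]
A bounded weak solution is a function $u\in L^\infty(\Omega_T)\cap L^1(0,T;W^{1,1}(\Omega))$ with $M(\cdot,\cdot,\nabla u)\in L^1(\Omega_T)$ which satisfies \eqref{eq:main} in the sense of distributions. We call it discontinuous if there is a point of $\Omega_T$ in every neighbourhood of which $\osc u\ge1/2$.
\end{Def}

\noindent By \eqref{eq:structure} and Young's inequality, the flux $\sigma=A(\cdot,\cdot,\nabla u)$ satisfies $\EE(\nabla u,\sigma)\in L^1(\Omega_T)$. Hence $u$ has a representative which is weakly continuous from $[0,T]$ to $L^2(\Omega)$, and we always use it.

\subsection{Main result}
For $\bq\in(1,\infty)^d$ let
$$
q_{\min}=\min_iq_i,\qquad \Sigma(\bq)=\frac1{q_{\min}}+\sum_{i:\ q_i>q_{\min}}\frac1{q_i}.
$$
The smallest exponent is counted once, whatever its multiplicity.

\begin{Def}[Regular set of exponents]\label{def:reg}
The set $\PP$ is regular if $\PP\subset\{\lambda\bq:\lambda\ge1\}$ for some $\bq\in\PP$ which satisfies one of the conditions
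\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $q_1=\dots=q_d$,
\item\label{R2} the $q_i$ are not all equal, $q_{\min}\ge2$ and $\Sigma(\bq)\le1$.
\end{enumerate}
\end{Def}

\begin{thm}[H\"older continuity]\label{thm:reg}
Let $\PP$ be regular and let Assumptions \ref{ass:p} and \ref{ass:A} hold. Then every bounded weak solution to \eqref{eq:main} has a representative which is locally H\"older continuous in $\Omega_T$. The H\"older exponent depends only on $d$, $\PP$, $L$ and $\|u\|_\infty$.
\end{thm}

\begin{thm}[Discontinuous solutions]\label{thm:irr}
In each of the following situations there are $T$, $\Lambda$ and measurable coefficients $a_i$ for which \eqref{eq:model} has a discontinuous bounded weak solution in $(0,T)\times K_1$.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} The vector of exponents is a suitable measurable function of $t$ with values in $\{\bp,\bq\}$, where $\bp,\bq\in(1,\infty)^d$ are any two non-proportional vectors. Here $\|a_i-1\|_\infty$ can be made arbitrarily small.
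\item\label{D2} The vector of exponents $\bp$ is constant, its coordinates are not all equal, and $p_{\min}<2$.
\item\label{D3} The vector of exponents $\bp$ is constant and $\Sigma(\bp)>1$.
\end{enumerate}
\end{thm}

\noindent Together these give the characterization.

\begin{thm}[Characterization]\label{thm:char}
For a nonempty compact set $\PP\subset(1,\infty)^d$ the following are equivalent:
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $\PP$ is regular,
\item\label{C2} all bounded weak solutions to all equations \eqref{eq:main} satisfying Assumptions \ref{ass:p} and \ref{ass:A} are locally H\"older continuous,
\item\label{C3} no equation \eqref{eq:model} with measurable $a_i$ and measurable $\bp=\bp(t)\in\PP$ has a discontinuous bounded weak solution.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{thm:reg} says that \ref{C1} implies \ref{C2}, which clearly implies \ref{C3}. Assume \ref{C3}. By \ref{D1}, the set $\PP$ lies on a ray from the origin. By \ref{D2} and \ref{D3}, its shortest element satisfies \ref{R1} or \ref{R2}.
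\end{proof}

\begin{Ex}
\begin{enumerate}[label=(E\arabic*)]
\item For constant exponents in the plane, continuity holds if and only if $p_1=p_2$ or $\min(p_1,p_2)\ge2$. Thus it holds for $(2,100)$ and fails for $(1.99,100)$.
\item In every dimension, continuity holds for $(2,\dots,2,q)$ with any $q\ge2$. This family contains the exponents of the unbounded solutions in \cite{Gia,Mar}.
\item Each of the vectors $(10,10)$, $(10,11)$, $(20,22)$ is regular by itself. Arbitrary measurable switching between the last two preserves H\"older continuity. Switching between the first two does not.
\item Bounded solutions to the $p(t,x)$-Laplace equation are locally H\"older continuous if $p$ is log-H\"older continuous in $x$, uniformly in $t$, and stays in a compact subset of $(1,\infty)$. The exponent may cross the value $2$ arbitrarily often.
\end{enumerate}
\end{Ex}

\begin{rem}
In \ref{D2} and \ref{D3} the constant $\Lambda$ depends on $\bp$, and we do not claim that it is close to $1$. Theorem \ref{thm:irr} says nothing about the case $a_i\equiv1$.
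\end{rem}

\section{Auxiliary results}

\subsection{Local energy equality}

\begin{lem}\label{lem:energy}
Let Assumptions \ref{ass:p} and \ref{ass:A} hold and let $u$ be a bounded weak solution with flux $\sigma$. Let $l=l(t)$ and $\varphi=\varphi(t,x)$ be Lipschitz functions, with $\varphi=0$ for $x$ outside a compact subset of $\Omega$. Then for all $0\le t_1<t_2\le T$
\begin{multline*}
\frac12\int_\Omega(l-u)_+^2\varphi\diff x\,\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int_{\{u<l\}}\sigma\cdot\nabla u\;\varphi\diff x\diff t\\
=\int_{t_1}^{t_2}\!\!\int_\Omega\Big[\frac12(l-u)_+^2\varphi_t+(l-u)_+\big(\sigma\cdot\nabla\varphi+(l'-f)\varphi\big)\Big]\diff x\diff t .
\end{multline*}
\end{lem}

\begin{proof}
Let $g^\eps$ denote the mollification of $g$ in space. The function $u^\eps$ is absolutely continuous in time and $\partial_tu^\eps=\DIV\sigma^\eps+f^\eps$ on $\supp\varphi$. We multiply this identity by $(l-u^\eps)_+\varphi$ and integrate. Since $u^\eps(t)\to u(t)$ in $L^2_{\rm loc}$ for every $t$, the only term whose limit is not obvious is
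$$
\int_{t_1}^{t_2}\!\!\int_\Omega\sigma\cdot G_\eps\diff x\diff t,\qquad G_\eps=\nabla\big((l-u^\eps)_+\varphi\big)^\eps .
$$
If $g$ is bounded, then $|\partial_ig^\eps|\le C/\eps$. Let $r$ be the infimum of $p_i(t,\cdot)$ over $B(x,\eps)$. Assumption \ref{ass:p} and Jensen's inequality give, at the point $(t,x)$,
$$
|\partial_ig^\eps|^{p_i}\le C\big(1+|\partial_ig^\eps|^{r}\big)\le C\big(1+(|\partial_ig|^{p_i})^\eps\big).
$$
Using this twice, we see that $M(\cdot,\cdot,G_\eps)$ is bounded in $L^1(\Omega_T)$. Moreover $G_\eps\to\nabla((l-u)_+\varphi)$ in $L^1(\Omega_T)$, so the integral over $\{|\sigma|\le R\}$ converges. By Young's inequality, the integral over $\{|\sigma|>R\}$ is at most $C\delta+C_\delta\iint_{\{|\sigma|>R\}}\EE(0,\sigma)$ in absolute value, for every $\delta>0$. We let $R\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Intrinsic scaling}\label{sec:scaling}
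In Sections \ref{sec:scaling}--\ref{sec:thin} and in Section \ref{sec:reg} we work under the assumptions of Theorem \ref{thm:reg}. We put $\omega_0=1+2\|u\|_\infty$. Unless stated otherwise, constants depend only on $d,\PP,L,\omega_0$. With $\bq$ from Definition \ref{def:reg}, let
$$
q=q_{\min},\qquad\alpha_i=\frac q{q_i}\in(0,1],\qquad M_0(\xi)=\sum_{i=1}^d|\xi_i|^{q_i},\qquad p(t,x)=\min_ip_i(t,x).
$$
Then $\alpha_ip_i(t,x)=p(t,x)\ge q$ for every $i$, and $M_0\le M+d$.

Fix $(t_0,x_0)\in\Omega_T$. Let $p_0(t)=p(t,x_0)$, and $p_0(t)=q$ for $t\le 0$. For a level $k\in(0,\omega_0]$ and a slope $s\ge1$ we define boxes and a measure on the time axis by
$$
K_r(k,s)=\big\{x:\ |x_i-x_{0,i}|<r\,k\,s^{-\alpha_i}\mbox{ for all }i\big\},\qquad \diff\mu_{k,s}=k^{-2}s^{p_0(t)}\diff t .
$$
The \emph{rescaling} of a function $v$ is
\begin{equation}\label{eq:rescale}
w(\tau,y)=\frac{v(t,x)}k,\qquad\tau=-\mu_{k,s}\big((t,t_0)\big),\qquad y_i=\frac{s^{\alpha_i}}{k}(x_i-x_{0,i}).
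\end{equation}
We use it in two situations:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $k$ and $s$ are constant. In this case we put $c=0$.
\item\label{S2} Condition \ref{R1} holds, $k=k(t)$ is Lipschitz, $s=k(t)/\rho$ with a constant $\rho$, and $\diff k/\diff\tau=-ck$ with a constant $c>0$. The boxes $K_r(k,s)=x_0+K_{r\rho}$ do not depend on $t$.
\end{enumerate}

\begin{lem}[Energy estimate]\label{lem:cacc}
Let $v=\pm u+\mathrm{const}$ be nonnegative in $[t_1,t_0]\times K_2(k,s)\Subset\Omega_T$, and let $w$ be its rescaling. Let $0<l\le1$, and let $0\le\zeta\le1$ be Lipschitz and vanish near $\partial K_2$. Then for $\tau(t_1)\le\tau_1<\tau_2\le0$
\begin{multline}\label{eq:cacc}
\int_{K_2}(l-w)_+^2\zeta^{p_+}\diff y\,\Big|_{\tau_1}^{\tau_2}+\int_{\tau_1}^{\tau_2}\!\!\int_{\{w<l\}}\Big(\frac1{C}M_0(\nabla w)+c\,w(l-w)\Big)\zeta^{p_+}\diff y\diff\tau\\
\le C\big(1+\|\zeta_\tau\|_\infty+\|\nabla\zeta\|_\infty^{p_+}\big)\,\big|\{w<l,\ \zeta>0,\ \tau_1<\tau<\tau_2\}\big| .
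\end{multline}
The constant $C$ does not depend on $k$, $s$, $c$ or $(t_0,x_0)$.
\end{lem}

\begin{proof}
We may assume that $v=u$, since the assumptions are invariant under the change of sign and the addition of constants. Put $\tilde\sigma_i=s^{\alpha_i-p_0}\sigma_i$ and $\tilde f=ks^{-p_0}f$. Then $|\tilde f|\le C$ and $\tilde\sigma\cdot\nabla w=s^{-p_0}\sigma\cdot\nabla u$. In $K_2(k,s)$ we have $|x-x_0|\le Cs^{-\min\alpha_i}$, so $s^{|p(t,x)-p_0(t)|}\le C$ by Assumption \ref{ass:p}. Since $\alpha_ip_i=p$ and $(\alpha_i-p)p_i'=-p$, condition \eqref{eq:structure} gives
\begin{equation}\label{eq:resc_structure}
\EE(\nabla w,\tilde\sigma)\le Cs^{-p_0}\EE(\nabla u,\sigma)\le C(\tilde\sigma\cdot\nabla w+1).
\end{equation}
We apply Lemma \ref{lem:energy} with the level $lk$ and $\varphi=k^{-2}\zeta^{p_+}$. In the new variables it reads
\begin{multline*}
\frac12\int(l-w)_+^2\zeta^{p_+}\Big|_{\tau_1}^{\tau_2}+\iint_{\{w<l\}}\big(\tilde\sigma\cdot\nabla w+c\,w(l-w)\big)\zeta^{p_+}\\
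=\iint\Big[\frac12(l-w)_+^2(\zeta^{p_+})_\tau+(l-w)_+\big(\tilde\sigma\cdot\nabla\zeta^{p_+}-\tilde f\zeta^{p_+}\big)\Big].
\end{multline*}
As $(p_+-1)p_i'\ge p_+$, for every $\delta>0$ we have
$$
|\tilde\sigma_i|\,\zeta^{p_+-1}|\partial_i\zeta|\le\delta|\tilde\sigma_i|^{p_i'}\zeta^{p_+}+C_\delta(1+|\nabla\zeta|^{p_+}).
$$
The first term on the right is absorbed by means of \eqref{eq:resc_structure}, and \eqref{eq:cacc} follows.
\end{proof}

\subsection{De Giorgi's lemma with data at one time}

\begin{lem}\label{lem:DG}
For every sufficiently small $\tau_0>0$ there is $\delta_0\in(0,1/2)$, independent of $k,s,c$, with the following property. Let $w$ be as in Lemma \ref{lem:cacc} on $[\tau_*,0]\times K_2$, where $\tau_*\in[-2\tau_0,-\tau_0]$. If
$$
|\{w(\tau_*)<1/32\}\cap K_1|\le\delta_0|K_1|,
$$
then $w\ge1/64$ a.e. in $(-\tau_0/2,0)\times K_{1/2}$.
\end{lem}

\begin{proof}
Let $r_n=(1+2^{-n})/2$ and $l_n=r_n/32$. For an integer $n_0$ to be chosen, put $\theta_n=\tau_*$ for $n\le n_0$ and $\theta_{n+1}=\theta_n+2^{-n-2}\tau_0$ for $n\ge n_0$. Then $\theta_n\le-\tau_0/2$, so it suffices to show that
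$$
Y_n=\big|\{w<l_n\}\cap\big((\theta_n,0)\times K_{r_n}\big)\big|\to0 .
$$
We use \eqref{eq:cacc} with $l=l_n$, $\tau_1=\theta_n$ and a standard cut-off function $\zeta$ which vanishes outside $K_{r_n}$ and equals $1$ on $(\theta_{n+1},0)\times K_{r_{n+1}}$. For $n<n_0$ we take $\zeta$ independent of time, and for $n\ge n_0$ we let it vanish at $\tau=\theta_n$. We drop the nonnegative term containing $c$ and use $|\xi|\le M_0(\xi)+d$. For $g=(l_n-w)_+\zeta^{p_+}$ this gives
$$
\sup_{\tau}\int(l_n-w)_+^2\zeta^{p_+}+\iint|\nabla g|\le C2^{np_+}\begin{cases}Y_n+\delta_0,&n<n_0,\\ Y_n/\tau_0,&n\ge n_0.\end{cases}
$$
For $\tau>\theta_{n+1}$ let $a(\tau)=|\{w(\tau)<l_{n+1}\}\cap K_{r_{n+1}}|$. The inequalities of Chebyshev and Sobolev yield
$$
a\le C4^n\int(l_n-w)_+^2\zeta^{p_+},\qquad a^{1-1/d}\le C2^n\int|\nabla g| .
$$
Since $Y_{n+1}\le(\sup a)^{1/d}\int a^{1-1/d}\diff\tau$, there are constants $C_0,b>1$ such that
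$$
Y_{n+1}\le C_0b^n\begin{cases}(Y_n+\delta_0)^{1+1/d},&n<n_0,\\ \tau_0^{-2}\,Y_n^{1+1/d},&n\ge n_0.\end{cases}
$$
Put $Z_n=C_0^db^{dn+d^2}Y_n$. As $Y_0\le2^{d+1}\tau_0$, we have $Z_0\le1/2$ for small $\tau_0$. For $\delta_0=0$ the first line reads $Z_{n+1}\le Z_n^{1+1/d}$. Hence we can choose first $n_0$ and then, by continuity, $\delta_0>0$ so that $Z_{n_0}<\tau_0^{2d}$. The second line reads $\tau_0^{-2d}Z_{n+1}\le(\tau_0^{-2d}Z_n)^{1+1/d}$, so $Z_n\to0$.
\end{proof}

\subsection{Isoperimetric lemma on thin boxes}\label{sec:thin}
When the level decreases, the intrinsic boxes become thin in the directions of the larger exponents. The next lemma shows that a function of finite energy cannot jump inside such a box, however thin it is. This is the only place where $\Sigma(\bq)\le1$ is used.

\begin{lem}\label{lem:thin}
Assume \ref{R2}, and order the variables so that $q_i=q$ exactly for $i\le m$. For all $\delta,E>0$ there is $\eps\in(0,1)$ with the following property. Let $g\in W^{1,1}(K_1)$, $0\le g\le1$ and $\int_{K_1}M_0(\nabla g)\le E$. Let $S=(-1,1)^m\times R$, where $R\subset(-\eps,\eps)^{d-m}$ is an open box. If both $\{g=0\}\cap S$ and $\{g=1\}\cap S$ have measure at least $\delta|S|$, then
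$$
|\{0<g<1\}\cap S|\ge\eps|S| .
$$
\end{lem}

\begin{proof}
Write $x=(x',y)$ with $x'\in B=(-1,1)^m$. For $0<h\le1$ let
$$
R_h=\prod_{i>m}(-h^{\alpha_i},h^{\alpha_i}),\qquad\beta=q-\sum_{i>m}\alpha_i .
$$
Then $h^q/|R_h|=2^{m-d}h^\beta$, and $\Sigma(\bq)\le1$ means that $\beta\ge1$. For a function $G=G(y)$ we have the anisotropic Morrey inequality
\begin{equation}\label{eq:morrey}
\osc_{R_h}G\le C\sum_{i>m}\Big(h^\beta\int_{R_h}|\partial_iG|^{q_i}\diff y\Big)^{1/q_i}.
\end{equation}
Indeed, by the inequalities of Poincar\'e and H\"older, the right-hand side bounds the mean oscillation over $R_h$. Since $\beta>0$, this bound can be summed over nested translates of the boxes $R_{2^{-n}h}$ shrinking to a given point.

By \eqref{eq:morrey}, for a.e. $x'$ the function $g(x',\cdot)$ has an essential limit $\bar g(x')$ at $y=0$, and
\begin{equation}\label{eq:trace}
\int_B\esssup_{y\in R_h}|g(x',y)-\bar g(x')|\diff x'\le C(E)\,h^{\beta/p_+}.
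\end{equation}
Suppose that the lemma fails for $g_n$, $S_n$ and $\eps_n\to0$. Passing to a subsequence, $g_n\to g$ in $L^1(K_1)$ and $\int M_0(\nabla g)\le E$. Comparing $\bar g_n$ and $\bar g$ with the averages over $R_h$, we deduce from \eqref{eq:trace} that $\bar g_n\to\bar g$ in $L^1(B)$. Also $|S_n|^{-1}\int_{S_n}|g_n-\bar g_n|\to0$ by \eqref{eq:trace}. Therefore $\int_B\bar g(1-\bar g)=0$, and the mean value of $\bar g$ lies in $[\delta,1-\delta]$. Thus $\bar g$ is a nonconstant characteristic function.

Let $j\le m$ and let $F_h$ be the set of $x'\in B\cap(B-he_j)$ with $\bar g(x'+he_j)\ne\bar g(x')$. For a.e. $x'\in F_h$, either one of the functions $g(x',\cdot)$ and $g(x'+he_j,\cdot)$ has oscillation at least $1/3$ in $R_h$, or they differ by at least $1/3$ a.e. in $R_h$. In both cases, using \eqref{eq:morrey} in the first one,
$$
1\le Ch^\beta\int_{R_h}\Big[M_0(\nabla g)(x',y)+M_0(\nabla g)(x'+he_j,y)+\frac{|g(x'+he_j,y)-g(x',y)|^q}{h^q}\Big]\diff y .
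$$
We integrate over $F_h$ and bound the difference quotient by $\partial_jg$ in $L^q$. Since $\beta\ge 1$ and $|R_h|\to0$,
$$
|F_h|\le Ch^\beta\int_{B\times R_h}M_0(\nabla g)=o(h)\qquad\mbox{as }h\to0 .
$$
Hence $\partial_j\bar g=0$ in the sense of distributions for all $j\le m$, a contradiction.
\end{proof}

\subsection{From general fluxes to diagonal coefficients}
The last auxiliary result is used for \ref{D2} and \ref{D3}. It allows us to look for a flux satisfying only the structure condition. Here the exponents are constant and arbitrary.

\begin{lem}\label{lem:lam}
Let $G\subset\R\times\R^d$ be a bounded open cylinder. Let $v$ be bounded, $v_t=\DIV\sigma$ in $G$ and $\EE(\nabla v,\sigma)\in L^1(G)$. Assume that on an open subset of full measure the pair $(\nabla v,\sigma)$ is continuous and
\begin{equation}\label{eq:pair}
0<\EE(\nabla v,\sigma)\le L\,\sigma\cdot\nabla v .
\end{equation}
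Then for some $\Lambda$ and some measurable $a_i$, equation \eqref{eq:model} has a bounded weak solution $u$ in $G$ with $|u-v|\le1/4$.
\end{lem}

\begin{proof}
We shall move the values of $(\nabla v,\sigma)$ into the open set
$$
U_\Lambda=\big\{(\xi,\sigma):\ \Lambda^{-1}|\xi_i|^{p_i}<\xi_i\sigma_i<\Lambda|\xi_i|^{p_i}\mbox{ for all }i\big\}.
$$
On this set $\sigma_i=a_i|\xi_i|^{p_i-2}\xi_i$ with $a_i=\xi_i\sigma_i/|\xi_i|^{p_i}\in(\Lambda^{-1},\Lambda)$.\\

\noindent\underline{Step 1: splitting of a point.} Let $z=(\xi,\sigma)$ with $\xi\cdot\sigma>0$. We find $\bar z=(\bar\xi,\bar\sigma)$ such that
$$
\bar\xi\cdot\bar\sigma=0\qquad\mbox{and}\qquad(\xi_i\pm\bar\xi_i)(\sigma_i\pm\bar\sigma_i)>0\quad\mbox{for all }i.
$$
Let $\delta>0$. If $\xi_i\sigma_i<0$, take $(\bar\xi_i,\bar\sigma_i)=(1+\delta)(\xi_i,-\sigma_i)$. If $\sigma_i=0$, take $(|\xi_i|+1,\delta)$, and if $\xi_i=0\neq\sigma_i$, take $(\delta,|\sigma_i|+1)$. Let $\Pi$ be the sum of the positive products $\xi_i\sigma_i$. For small $\delta$, the indices treated so far contribute a number in $[0,\Pi)$ to $\bar\xi\cdot\bar\sigma$. We cancel it by taking $\theta(\xi_i,-\sigma_i)$ for the remaining indices, with a suitable $\theta\in[0,1)$.

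The same $\bar z$ works in a neighbourhood of $z$. The dilations $(\xi_i,\sigma_i)\mapsto(\lambda^{1/p_i}\xi_i,\lambda^{1/p_i'}\sigma_i)$ preserve $U_\Lambda$ and multiply $\EE$ and $\xi\cdot\sigma$ by $\lambda$. The set $\{\EE=1,\ \xi\cdot\sigma\ge1/L\}$ is compact. Hence there is one $\Lambda$ such that every $z$ with $0<\EE(z)\le L\,\xi\cdot\sigma$ admits $\bar z$ with
$$
\bar\xi\cdot\bar\sigma=0,\qquad z\pm\bar z\in U_\Lambda,\qquad\EE(z\pm\bar z)<\Lambda\EE(z).
$$
Now let $z=(\nabla v,\sigma)$. By Vitali's theorem, we cover almost all of $G$ by disjoint open cubes $O$, each equipped with $z_0$, $\bar z$ as above and $r>0$, so that the following holds. The field $z$ is continuous in $O$ with values in $B(z_0,r)$, the balls $B(z_0\pm\bar z,r)$ lie in $U_\Lambda$, and on these balls $\EE\le\Lambda\inf_O\EE(z)$.\\

\noindent\underline{Step 2: oscillations in one cube.} Choose a unit vector $\nu\perp\bar\sigma$ with $\bar\xi=\beta\nu$. Let $B$ be a skew-symmetric matrix with $B\nu=\bar\sigma$. For $\varphi\in C_c^\infty(O)$ the pair
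$$
w=\beta\,\partial_\nu\varphi,\qquad\varrho=\beta\varphi_t\,\nu+B\nabla\partial_\nu\varphi
$$
satisfies $w_t=\DIV\varrho$. If $\varphi=n^{-2}\chi(t,x)H(n\,\nu\cdot x)$ with a cut-off function $0\le \chi\le 1$ and a smooth periodic $H$, then
$$
w=O(1/n),\qquad(\nabla w,\varrho)=\chi\,H''(n\,\nu\cdot x)\,\bar z+O(1/n).
$$
Suppose that in an open set $O'\subset O$ the current field $z$ is continuous and at distance less than $r$ from the segment $[z_0-\bar z,z_0+\bar z]$. Initially $O'=O$. Choose finitely many disjoint closed cubes filling at least half of $O'$, on each of which $|z-z_0-\theta\bar z|<r$ for some $\theta\in(-1,1)$. In such a cube we add $(w,\varrho)$ to the current pair. We take $\chi=1$ on most of the cube, and we let $H''$ have values in $[-1-\theta,1-\theta]$ and be equal to an endpoint on intervals filling most of the period. For large $n$ the new field is still at distance less than $r$ from the segment. It lies in $B(z_0+\bar z,r)\cup B(z_0-\bar z,r)$ on finitely many closed polyhedra filling at least half of the cube.

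We remove these polyhedra from $O'$ and repeat, with $|w|\le2^{-j-2}$ in the $j$-th step, $j\ge1$. Each step removes at least a quarter of the measure. So the fields stay bounded in $O$ and, at almost every point, they change only finitely many times. The limit field lies in $U_\Lambda$, and its energy $\EE$ is pointwise at most $\Lambda$ times the original one. By this bound, the perturbations in all the cubes $O$ can be summed in $L^1(G)$. The resulting function $u$ has the required properties.
\end{proof}

\section{Proof of the regularity result (Theorem \ref{thm:reg})}\label{sec:reg}
\noindent We keep the notation of Section \ref{sec:scaling} and define the intrinsic cylinders
$$
Q_{\theta,r}(\omega,s)=\big\{t<t_0:\ \mu_{\omega,s}\big((t,t_0)\big)<\theta\big\}\times K_r(\omega,s).
$$

\begin{lem}[Reduction of oscillation]\label{lem:osc}
There are $\Theta\ge1$ and $\eta\in(0,1/2)$ with the following property. Let $0<\omega\le\omega_0$, $s\ge1/\eta$ and $Q_{\Theta,2}(\omega,s)\Subset\Omega_T$. If $\osc u\le\omega$ in $Q_{\Theta,2}(\omega,s)$, then $\osc u\le(1-\eta)\omega$ in $Q_{\eta,\eta}(\omega,s)$.
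\end{lem}

\noindent Let $v_+=u-\essinf u$, the infimum being taken over $Q_{\Theta,2}(\omega,s)$, and let $v_-=\omega-v_+$. Both functions have values in $[0,\omega]$ there. It suffices to show that one of them is at least $\eta\omega$ in $Q_{\eta,\eta}(\omega,s)$. We fix a small $\tau_0\in(0,1)$ and the corresponding $\delta_0$ from Lemma \ref{lem:DG}.

\subsection{Proof of Lemma \ref{lem:osc} under \ref{R2}}
Integers $J<n_1<n$ will be chosen below, in this order. We set $\Theta=2^{np_++1}$ and $\eta=2^{-n-6}\tau_0$. For $0\le j\le n$ let
$$
k_j=2^{-j}\omega,\qquad s_j=2^{-j}s\ge1,\qquad K^j=K_1(k_j,s_j),\qquad\mu_j=\mu_{k_j,s_j},
$$
and let $w_j^\pm$ be the rescalings of $v_\pm$ with the parameters $k_j,s_j$. The $i$-th side of $K^j$ is $2^{-j(1-\alpha_i)}$ times that of $K^0$. Moreover
$$
\diff\mu_j=2^{-j\gamma(t)}\diff\mu_0,\qquad\gamma(t)=p_0(t)-2\in[0,p_+],
$$
where we used $q\ge2$. Choose $t_1<t_2<t_0$ with $\mu_n((t_1,t_2))=\mu_n((t_2,t_0))=\tau_0$, and put $I=(t_1,t_2)$. Then $\mu_0((t_1,t_0))<\Theta$ and $\mu_j(I)\ge\tau_0$ for $j\le n$. Let $\hat\mu_j=\mu_j/\mu_j(I)$ on $I$.

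For a.e. $t\in I$ define
$$
E_j(t)=\sum_\pm\int_{K_1\cap\{w_j^\pm<1\}}M_0(\nabla w_j^\pm)\diff y ,
$$
where the functions are taken at the rescaled time corresponding to $t$. Estimate \eqref{eq:cacc} with $l=1$ and a cut-off function independent of time gives
$$
\int_IE_j\diff\mu_j\le C(1+\mu_j(I))\le\frac E4\,\mu_j(I),
$$
where $E$ does not depend on $J,n_1,n$. Hence the sets $G_j=\{t\in I:E_j(t)\le E\}$ satisfy $\hat\mu_j(G_j)\ge3/4$.

Let $\eps$ be given by Lemma \ref{lem:thin} for $\delta_0$ and $2^{p_+}E$. We choose $J>2/\eps$, then a multiple $n_1$ of $J$ with $n_1\ge16p_+J^2$, and then $n>n_1$ such that $2^{-(n-n_1)(1-\alpha_i)}\le\eps$ whenever $\alpha_i<1$.\\

\noindent\underline{Step 1: a time which is good for many levels.} The measures $\hat\mu_j$ can be almost mutually singular for distant indices. We show that they almost coincide on some long block of indices. For real $a\ge0$ let
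$$
\rho_a=\frac{2^{-a\gamma}}{\int_I2^{-a\gamma}\diff\mu_0},\qquad\bar\gamma(a)=\int_I\gamma\rho_a\diff\mu_0\in[0,p_+],
$$
so that $\hat\mu_j=\rho_j\mu_0$. Then $\partial_a\rho_a=-\ln2\,(\gamma-\bar\gamma)\rho_a$ and $\bar\gamma'=-\ln2\int_I(\gamma-\bar\gamma)^2\rho_a\diff\mu_0$. By the Cauchy--Schwarz inequality, $\|\partial_a\rho_a\|_{L^1(I,\mu_0)}^2\le-\bar\gamma'(a)$. Therefore
$$
\int_0^{n_1}\|\partial_a\rho_a\|_{L^1(I,\mu_0)}^2\diff a\le p_+ .
$$
On some block $[j_0,j_0+J]\subset[0,n_1]$ with integer endpoints, the integral is at most $p_+J/n_1$. For $j_0<j\le j_0+J$ we get
$$
\|\rho_j-\rho_{j_0}\|_{L^1(I,\mu_0)}\le(p_+J^2/n_1)^{1/2}\le1/4,
$$
and so $\hat\mu_{j_0}(G_j)\ge1/2$. Summing over $j$, we find $t_*\in I$ which belongs to at least $J/2$ of these sets $G_j$. Such times form a set of positive measure, so we may assume that $u(t_*)\in W^{1,1}(\Omega)$.\\

\noindent\underline{Step 2: conclusion.} One of the functions $v_\pm$, call it $v$, satisfies $v(t_*)\ge\omega/2$ on at least half of $K^n$. Let $w_j$ be its rescalings. We claim that
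\begin{equation}\label{eq:claim}
|\{v(t_*)<k_n\}\cap K^n|\le\delta_0|K^n| .
\end{equation}
Suppose not, and let $1\le j\le n_1$ be such that $t_*\in G_j$. Consider $g=\min\{1,(2w_j-1)_+\}$ at the time $t_*$. It satisfies $\int_{K_1}M_0(\nabla g)\le2^{p_+}E$. It equals $1$ where $v\ge\omega/2$ and $0$ where $v<k_n$. In the variables of $w_j$, the box $K^n$ has half-sides $2^{-(n-j)(1-\alpha_i)}$, so it is an admissible set $S$ in Lemma \ref{lem:thin}. We obtain
$$
|\{k_{j+1}<v(t_*)<k_j\}\cap K^n|\ge\eps|K^n| .
$$
These sets are disjoint and there are more than $1/\eps$ of them, which is impossible.

By \eqref{eq:claim}, Lemma \ref{lem:DG} applies to $w_n$ with $\tau_*=-\mu_n((t_*,t_0))$. It gives $v\ge k_n/64\geq\eta\omega$ in $Q_{\tau_0/2,1/2}(k_n,s_n)$. This cylinder contains $Q_{\eta,\eta}(\omega,s)$, because $\mu_n\le\mu_0$. \qed

\subsection{Proof of Lemma \ref{lem:osc} under \ref{R1}}\label{sec:iso}
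Now $p_0-2$ may change sign, and we work with a single level which moves in time. Let $c\ge1$ be a large constant and put
$$
\rho=\omega/s,\qquad\kappa=\tfrac12e^{-2c\tau_0},\qquad\Theta=2\kappa^{-p_+},\qquad\eta=\kappa\tau_0/64 .
$$
We solve the Carath\'eodory problem
$$
k'(t)=-c\,k^{-1}(k/\rho)^{p_0(t)},\qquad k(t_0)=\kappa\omega
$$
backwards in time. With $\tau$ as in \ref{S2} we have $k=\kappa\omega e^{-c\tau}$ and $k/\rho\ge\kappa s\ge1$. As long as $k\le\omega$, the density of $\diff\tau$ with respect to $\mu_{\omega,s}$ is $(k/\omega)^{p_0-2}\in[\kappa^{p_+},\kappa^{-1}]$. Hence $\tau$ reaches the value $-2\tau_0$ within the time interval of $Q_{\Theta,2}(\omega,s)$, and at that time $k=\omega/2$. So the rescaling $w$ of one of the functions $v_\pm$ satisfies $w(-2\tau_0)\ge1$ on at least half of $K_1$.

We use \eqref{eq:cacc} twice, with $l=1$, $\tau_1=-2\tau_0$ and $\zeta$ independent of time. First let $\zeta$ be supported in $K_1$ and equal to $1$ on $7/8$ of it. If $\tau_0$ was fixed small enough, independently of $c$, then for all $\tau\in[-2\tau_0,0]$
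$$
\frac1{|K_1|}\int_{K_1}(1-w(\tau))_+^2\diff y\le\frac12+\frac18+C\tau_0\le\frac34 .
$$
It follows that $|\{w(\tau)>1/16\}\cap K_1|\ge|K_1|/8$. Poincar\'e's inequality for the truncation of $w$ between $1/32$ and $1/16$ gives, for a.e. $\tau$,
\begin{equation}\label{eq:poinc}
|\{w(\tau)<1/32\}\cap K_1|\le C\int_{K_1\cap\{1/32<w<1/16\}}|\nabla w|\diff y .
\end{equation}
Next let $\zeta=1$ on $K_1$, and put $Q=(-2\tau_0,0)\times K_1$. This time we keep the term containing $c$ and get
$$
\iint_{Q\cap\{w<1\}}|\nabla w|^q+c\,\big|Q\cap\{1/32<w<1/16\}\big|\le C .
$$
Integrating \eqref{eq:poinc} and using H\"older's inequality, we find
$$
|Q\cap\{w<1/32\}|\le Cc^{-1/q'}.
$$
We fix $c$ so that the right-hand side is less than $\delta_0\tau_0$. Then the assumption of Lemma \ref{lem:DG} holds at some $\tau_*\in[-2\tau_0,-\tau_0]$. Thus the chosen function $v_\pm$ is at least $\kappa\omega/64$ for $\tau>-\tau_0/2$ and $x\in K_{1/2}(\omega,s)$. This region contains $Q_{\eta,\eta}(\omega,s)$. \qed

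\subsection{Iteration}
\begin{proof}[Proof of Theorem \ref{thm:reg}]
Choose $H\ge\Theta/\eta$ such that $2H^{-\alpha_i}\le\eta$ for all $i$. Put
$$
\omega_n=(1-\eta)^n\omega_0,\qquad s_n=H^ns_0,\qquad Q^n=Q_{\Theta,2}(\omega_n,s_n).
$$
Given a compact subset of $\Omega_T$, we fix $s_0\ge1/\eta$ so large that $Q^0\Subset\Omega_T$ for all its points $(t_0,x_0)$. Since $\mu_{\omega_{n+1},s_{n+1}}\ge H\mu_{\omega_n,s_n}$, we have $Q^{n+1}\subset Q_{\eta,\eta}(\omega_n,s_n)$. Lemma \ref{lem:osc} and induction give $\osc_{Q^n}u\le\omega_n$.

The cylinder $Q^n$ contains $(t_0-r_n,t_0)\times(x_0+K_{r_n})$ with $r_n=s_0^{-p_+}(4H^{p_+})^{-n}$. Hence, for small $r$, the oscillation of $u$ in $(t_0-r,t_0)\times(x_0+K_r)$ is at most $C(s_0)\,r^\vartheta$, where $(4H^{p_+})^{-\vartheta}=1-\eta$. The bound is locally uniform in $(t_0,x_0)$, and the theorem follows.
\end{proof}

\section{Proof of the irregularity result (Theorem \ref{thm:irr})}
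\noindent A solution depending on some of the variables is also a solution in all of them, with $a_i=1$ in the additional directions. We may therefore discard variables. We also shift time freely.

We recall two standard facts about \eqref{eq:model} with constant exponents.
\begin{itemize}
\item The homogeneous Dirichlet problem in a cube with a bounded initial value $u_0$ has a solution, by the monotonicity method \cite[Chapter 2]{Lions}. It is continuous in time with values in $L^2$, satisfies the energy equality, and lies between $\min\{0,\essinf u_0\}$ and $\max\{0,\esssup u_0\}$. In particular, any bounded weak solution can be continued past its final time: we solve this problem with $a_i=1$, starting from the weak limit of the solution.
\item Let $u\ge0$ be a solution and let $w$ be a Lipschitz subsolution in $(t_1,t_2)\times R$, where $R$ is a rectangle. If $w\le0$ on $\partial R$ and $w\le u$ at $t=t_1$, then $w\le u$. This follows by testing with $(w-u-\delta)_+$, $\delta>0$.
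\end{itemize}

\subsection{Switching exponents: proof of \ref{D1}}
Since $\bp$ and $\bq$ are not proportional, we may assume that $d=2$ and
\begin{equation}\label{eq:ratios}
\frac{q_1}{q_2}<\frac{p_1}{p_2}.
\end{equation}
We denote the variables by $(x,y)$ and write $R(\rho_1,\rho_2)=(-\rho_1,\rho_1)\times(-\rho_2,\rho_2)$ and $\Phi_r(s)=|s|^{r-2}s$. Let us measure $x$ in units of $\rho_1$ and $y$ in units of $\rho_2$. With the time units $\rho_1^{p_1}$ and $\rho_2^{q_2}$, the equations with exponents $\bp$ and $\bq$ become, respectively,
\begin{align}
u_t&=\partial_x\big(a_1\Phi_{p_1}(u_x)\big)+\kappa_1\partial_y\big(a_2\Phi_{p_2}(u_y)\big),&\kappa_1&=\rho_1^{p_1}\rho_2^{-p_2},\label{eq:xphase}\\
u_t&=\kappa_2\partial_x\big(a_1\Phi_{q_1}(u_x)\big)+\partial_y\big(a_2\Phi_{q_2}(u_y)\big),&\kappa_2&=\rho_2^{q_2}\rho_1^{-q_1}.\label{eq:yphase}
\end{align}
Put $\kappa(\rho_1,\rho_2)=\kappa_1+\kappa_2$. Because of \eqref{eq:ratios} this number can be small, and then each vector of exponents acts essentially in one direction. The setting is invariant under exchanging the two axes together with the two vectors.

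A \emph{control} on a rectangle $R$ consists of finitely many consecutive time intervals, a choice of $\bp$ or $\bq$ on each of them, and coefficients $a_1,a_2$ in $R$. The next lemma doubles the length of a rectangle on which $u$ is large. Almost nothing is lost in the value of $u$, but the rectangle becomes much thinner.

\begin{lem}[Doubling]\label{lem:double}
There is $C_*\ge2$, depending on $\bp$ and $\bq$, such that the following holds for $0<\eps\le1/C_*$ and $N=\eps^{-C_*}$. Let $\rho_1,\rho_2\in(0,1)$ satisfy
\begin{equation}\label{eq:kappa}
\kappa(\rho_1,r)\le1/N\qquad\mbox{for all }r\in[e^{-N}\rho_2,\rho_2].
\end{equation}
Then there is a control on $R(3\rho_1,\rho_2)$, of duration at most $\rho_1+\rho_2$ and with $|a_i-1|\le\eps$, which has the following property. If $h\le1$ and a solution $u\ge0$ satisfies $u\ge h$ in $R(\rho_1,\rho_2)$ at the initial time, then $u\ge h-\eps$ in $R(2\rho_1,e^{-N}\rho_2)$ at the final time. The same holds with the axes exchanged.
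\end{lem}

\begin{proof}
Constants in this proof depend only on $\bp$ and $\bq$, and $\eps$ is small. It suffices to obtain $|a_i-1|\le C\eps$ and $u\ge h-C\eps$, since we can then replace $\eps$ by $\eps^2$.

Fix an integer $m\ge3$ such that $(m-1)(r-1)\ge1$ for all four exponents $r$. For $\lambda\geq 0$ let $F_\lambda(x)=2(|x|-\lambda)_+^m$. The functions $\Phi_r(F_\lambda')$ are Lipschitz on $[-3,3]$, uniformly in $\lambda$. We use the parameters
$$
\mu=\eps^{mp_1},\qquad\delta=\eps^6\mu,\qquad\ell=\mu\delta,\qquad\ell_*=\eps^3\ell,\qquad\gamma=\eps\ell_*,\qquad\gamma_*=\frac{\gamma}{2m\,3^{m-1}},
$$
which satisfy $\delta^2=\ell_*^2/\ell=\eps^2\gamma$. The control consists of many cycles, each made of two time intervals.\\

\noindent\underline{One cycle.} We work in the rescaled variables and assume that $\kappa_1,\kappa_2\le\ell$ and $0\le\lambda\le2$. We show that a cycle, independent of $h\le 1$ and $u$, turns the bound
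\begin{equation}\label{eq:before}
u\ge h-F_\lambda(x)\quad\mbox{in }R(3,1)
\end{equation}
into the bound
\begin{equation}\label{eq:after}
u\ge h-2\eps\gamma-F_{\lambda+\gamma_*}(x)\quad\mbox{in }R(3,\eps^2\gamma).
\end{equation}
In the first interval we move mass horizontally so as to create a vertical gradient. In the second one we use this gradient to move mass vertically onto the line $y=0$.

Fix $b,\beta,\phi,\psi\in C_c^\infty(-1,1)$ such that
\begin{gather*}
b\ge0,\qquad\sum_{k\in\mathbb Z}b(\cdot-k)=1,\qquad\int\beta=\int b=1,\qquad\int\phi=\int\psi=0,\\
\supp\phi\subset(-\tfrac12,\tfrac12),\qquad\phi=1\mbox{ on }\supp\beta,\qquad\psi(0)=1 .
\end{gather*}
Fix also $0\le\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and let $\vartheta(y)=\int_0^y\chi^m$. For a function $g$ supported in $(-1,1)$ we write
$$
g^\sharp(x)=\sum_{k\in\mathbb Z,\ \delta|k|\ge\lambda+\eps/2}g(x/\delta-k).
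$$
Then $g^\sharp=0$ for $|x|\le\lambda+\eps/4$, and $b^\sharp=1$ for $|x|\ge\lambda+\eps$. Define
\begin{gather*}
W_0=h-F_\lambda(x)-F_1(2y),\\
W_1=\ell\,\phi^\sharp(x)\,\vartheta(y/\ell)+\gamma\,(b-\beta)^\sharp(x),\qquad W_2=\gamma\,\beta^\sharp(x)\,\psi(y/\ell_*),\\
V_1(x,y)=\int_0^xW_1(x',y)\diff x',\qquad V_2(x,y)=\int_{-1}^yW_2(x,y')\diff y' .
\end{gather*}
By \eqref{eq:before}, $u\ge W_0$ initially. On $\partial R(3,1)$ we have $W_0\le-1$, while $|W_1|+|W_2|\le C\ell$. So both barriers below are negative on $\partial R(3,1)$.

In the first interval we use \eqref{eq:xphase} for $0\le t\le\delta^2$. We put
$$
w=W_0+\frac t{\delta^2}W_1-C_1t,\qquad a_2=1,\qquad a_1\Phi_{p_1}(w_x)=\Phi_{p_1}(\partial_xW_0)+\frac{V_1}{\delta^2}.
$$
For $|x|\le\lambda+\eps/4$ the last relation holds with $a_1=1$. Elsewhere $|\partial_xW_0|\ge\eps^{m-1}/C$. Since $\phi$ and $b-\beta$ have zero integral,
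$$
|\partial_xW_1|+|V_1|/\delta^2\le C\mu .
$$
By the choice of $\mu$, the relation defines $a_1$ with $|a_1-1|\le C\eps$. We have $\partial_x(a_1\Phi_{p_1}(w_x))\ge W_1/\delta^2-C$. Furthermore
$$
w_y=-2F_1'(2y)+t\delta^{-2}\phi^\sharp(x)\chi^m(y/\ell),
$$
and the two terms have disjoint supports. So $\Phi_{p_2}(w_y)$ is Lipschitz in $y$ with constant $C/\ell$. As $\kappa_1\le\ell$, the function $w$ is a subsolution for a large constant $C_1$. At the end of the interval, $u\ge W_0+W_1-C_1\delta^2$.

In the second interval we use \eqref{eq:yphase} for $0\le t\le\ell_*^2$. We put $a_1=1$ and
\begin{gather*}
w=W_0+W_1-C_1\delta^2+\frac t{\ell_*^2}W_2-\frac{C_2t}{\ell},\\
a_2\Phi_{q_2}(w_y)=\Phi_{q_2}\big(\partial_y(W_0+W_1)\big)+\frac{V_2}{\ell_*^2}.
\end{gather*}
Outside the set $\{\beta^\sharp(x)\ne0,\ |y|<\ell_*\}$ both $\partial_yW_2$ and $V_2$ vanish, and we take $a_2=1$. On this set $\partial_y(W_0+W_1)=1$ and $|\partial_yW_2|+|V_2|/\ell_*^2\le C\eps$, so $|a_2-1|\le C\eps$. As before, $\partial_y(a_2\Phi_{q_2}(w_y))\ge W_2/\ell_*^2-C/\ell$. For $|x|\le\lambda+\eps/4$ we have $w_x=-F_\lambda'$. Elsewhere $\eps^{m-1}/C\le|w_x|\le C$ and $|w_{xx}|\le C\eps^{-6}$. Hence $\Phi_{q_1}(w_x)$ is Lipschitz in $x$ with constant $C\eps^{-m-5}\le C/\ell$. So $w$ is a subsolution for a large constant $C_2$.

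On the line $y=0$ we have $W_1+W_2=\gamma b^\sharp$, and $|w_y|\le C$ everywhere. Therefore, at the end of the cycle,
$$
u\ge h-F_\lambda+\gamma b^\sharp-C\eps^2\gamma\qquad\mbox{in }R(3,\eps^2\gamma).
$$
This implies \eqref{eq:after}, because for $|x|\le3$
$$
F_\lambda-F_{\lambda+\gamma_*}\le\gamma\Big(\frac{(|x|-\lambda)_+}3\Big)^{m-1}\le\gamma\,(b^\sharp+\eps).
$$

\noindent\underline{Repetition.} Since $u\ge0$ and $h\le1$, the assumption of the lemma gives \eqref{eq:before} with $\lambda=0$. We run $n=\lceil2/\gamma_*\rceil$ cycles, multiplying the unit of $y$ by $\eps^2\gamma$ after each of them. Then $u\ge h-2n\eps\gamma\ge h-C\eps$ in $R(2\rho_1,(\eps^2\gamma)^n\rho_2)$. For large $C_*$ we have $(\eps^2\gamma)^n\ge e^{-N}$ and $1/N\le\ell$, so \eqref{eq:kappa} guarantees $\kappa_1,\kappa_2\le\ell$ in every cycle. The total duration is at most $n(\delta^2\rho_1^{p_1}+\ell_*^2\rho_2^{q_2})\le\rho_1+\rho_2$.
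\end{proof}

\noindent Lemma \ref{lem:double} cannot be used forever in one direction, because the rectangles would become too thin for \eqref{eq:kappa}. We therefore let two rectangles, one with $u$ close to $1$ and one with $u$ close to $0$, approach the origin along the two axes in turn.

\begin{proof}[Proof of \ref{D1}]
Choose $q_1/q_2<\theta_1<\theta_2<p_1/p_2$. Let $s_0=1$, let $s_{j+1}=\theta_2s_j$ for even $j$, and let $s_{j+1}=s_j/\theta_1$ for odd $j$. Then $s_{j+2}=(\theta_2/\theta_1)s_j$, so $s_j$ grows exponentially. The number $D_j=e^{-s_j}$ will be a horizontal length for even $j$ and a vertical length for odd $j$. By the choice of $\theta_1$ and $\theta_2$, there is $c>0$ with
\begin{equation}\label{eq:cone}
\kappa(D_j,D_{j+1})\le2e^{-cs_j}\quad(j\mbox{ even}),\qquad\kappa(D_{j+1},D_j)\le2e^{-cs_j}\quad(j\mbox{ odd}).
\end{equation}
Fix an integer $n>2C_*$ and a large even $j_0$. Put $n_j=j^n$ and $h_j=1-4\sum_{j_0\le i<j}i^{-2}\ge3/4$. For even $j$ let
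$$
B_j^\pm=(\pm D_j,0)+R(2^{-n_j}D_j,D_{j-1}),
$$
and for odd $j$ define $B_j^\pm$ in the same way with the axes exchanged.

We solve the homogeneous Dirichlet problem in $K_1$ on consecutive time intervals. The initial value $u_0\in C_c^\infty(K_1)$ has values in $[0,1]$, equals $1$ on $B_{j_0}^+$ and vanishes on $B_{j_0}^-$. Both $u$ and $1-u$ are nonnegative solutions to the equation. We construct times $0=t_{j_0}<t_{j_0+1}<\dots$ such that
\begin{equation}\label{eq:state}
u(t_j)\ge h_j\mbox{ in }B_j^+,\qquad1-u(t_j)\ge h_j\mbox{ in }B_j^- .
\end{equation}
Lemma \ref{lem:double} will always be applied to $u$ and $1-u$ simultaneously, with two translates of the same control on disjoint rectangles. Outside these rectangles we put $a_i=1$. Assume \eqref{eq:state}. By symmetry we may take $j$ even.

First we lengthen the rectangles. We apply the lemma $n_j-2$ times around the points $(\pm D_j,0)$, with $\eps=j^{-2}/n_j$. We start from the half-sides $2^{-n_j}D_j$ and $2D_{j+1}e^{n_jN}$. The latter is smaller than $D_{j-1}$, because $n_jN$ is a power of $j$ while $s_{j+1}-s_{j-1}$ grows exponentially. The two controls act in $\{x>0\}$ and in $\{x<0\}$. The result is the lower bound $h_j-j^{-2}$ in $(\pm D_j,0)+R(D_j/4,2D_{j+1})$.

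Next we let the rectangles pass each other. We keep only their parts
$$
\pm(D_j,D_{j+1})+R(D_j/4,D_{j+1})
$$
and apply the lemma three times with $\eps=j^{-2}$. Now the controls act in $\{y>0\}$ and in $\{y<0\}$. The result is the lower bound $h_{j+1}$ in
$$
\pm(D_j,D_{j+1})+R\big(2D_j,\ \exp(-3j^{2C_*})D_{j+1}\big).
$$
Since $n>2C_*$, these rectangles contain $B_{j+1}^\pm$. This is \eqref{eq:state} for $j+1$.

All horizontal and vertical half-sides occurring in this step differ from $D_j$ and $D_{j+1}$, respectively, by a factor of at most $\exp(j^C)$. Also $N\le j^C$, with $C$ independent of $j$ and $j_0$. So \eqref{eq:cone} implies \eqref{eq:kappa} in every application of the lemma, provided $j_0$ is large. All the rectangles then lie in $K_1$, and $|a_i-1|\le j_0^{-2}$.

Finally, $t_{j+1}-t_j\le(n_j+1)(D_j+D_{j-1})$, so $t_j$ increases to a finite time $t_\infty$. By the energy equality, $u$ is a bounded weak solution in $(0,t_\infty)\times K_1$. We continue it past $t_\infty$ with the exponents $\bp$. The rectangles $B_j^\pm$ shrink to the origin and $u\in C([0,t_\infty);L^2)$. Hence \eqref{eq:state} shows that $\osc u\ge1/2$ in every neighbourhood of $(t_\infty,0)$.
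\end{proof}

\subsection{An anisotropic angle: proof of \ref{D3}}\label{sec:stat}
We keep only one of the variables with the smallest exponent. Since $\Sigma(\bp)>1$, at least one larger exponent is present. So we may assume that $p=p_1<p_i$ for $2\le i\le d$ and $\sum_i1/p_i>1$. Put
$$
\alpha_i=\frac p{p_i}\in(0,1)\quad(i\ge2),\qquad\alpha=\sum_{i\ge2}\alpha_i,\qquad\kappa=\alpha+1-p\in(0,d-1).
$$
Outside the $x_1$-axis we introduce coordinates $v\in(-1,1)$, $r>0$ and $\omega=(\omega_2,\dots,\omega_d)\in\mathbb S^{d-2}$ by
$$
x_1=rv,\qquad x_i=\ell_i\omega_i,\qquad\mbox{where }\ \ell_i=r^{\alpha_i}s^{1-\alpha_i},\quad s=1-v^2 .
$$
They are uniquely determined by $\sum_{i\ge2}x_i^2/\ell_i^2=1$. Indeed, for fixed $x_1>0$ each $\ell_i$ decreases from $\infty$ to $0$ as $v$ runs through $(0,1)$. The case $x_1<0$ is symmetric, and for $x_1=0$ we have $v=0$ and $\ell_i=r^{\alpha_i}$. Let
$$
m=\sum_{i\ge2}\alpha_i\omega_i^2,\qquad\Delta=ms+2v^2(1-m),\qquad E=(s/r)^p .
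$$
The function $\Delta$ lies between two positive constants. From
$$
\diff x_1=r\diff v+v\diff r,\qquad\sum_{i\ge2}\frac{\omega_i}{\ell_i}\diff x_i=\frac mr\diff r-\frac{2v(1-m)}s\diff v
$$
we find that the Jacobian of the coordinates is $J=\Delta\,r^\alpha s^{d-2-\alpha}$, and that
$$
\partial_1v=\frac{ms}{\Delta r},\qquad\partial_iv=-\frac{sv\,\omega_i}{\Delta\,\ell_i}\quad(i\ge2).
$$
Since $s/\ell_i=E^{1/p_i}$, we have $|\partial_iv|\le CE^{1/p_i}$ for all $i$.

Let $\psi=r^\kappa s^{d-1-\kappa}$ and
$$
\sigma=\frac1J\Big(\psi_r\frac{\partial x}{\partial v}-\psi_v\frac{\partial x}{\partial r}\Big).
$$
Outside the axis $\DIV\sigma=J^{-1}(\psi_{rv}-\psi_{vr})=0$ and $\sigma\cdot\nabla\psi=0$. Using $\psi/J=rE/\Delta$ we compute $\sigma\cdot\nabla v=\kappa E/\Delta$ and
$$
\sigma_1=\frac{rE}{\Delta s}\big(\kappa s+2v^2(d-1-\kappa)\big),\qquad\sigma_i=\frac{2vE\,x_i}{\Delta s}\big((d-1)\alpha_i-\kappa\big)\quad(i\ge2).
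$$
Hence $|\sigma_i|\le CE^{1/p_i'}$ for all $i$, and \eqref{eq:pair} holds.

The function $r$ is bounded in $K_1$. This follows from $x_1=rv$ if $|v|\ge1/2$, and from $\sum x_i^2/\ell_i^2=1$ otherwise. Since $EJ\le Cr^{\kappa-1}$ and $\kappa>0$, we have $E\in L^1(K_1)$. The bounded function $v$ extends continuously to $\R^d\setminus\{0\}$. Thus it is absolutely continuous on almost all lines parallel to the axes, and $v\in W^{1,1}(K_1)$.

Let $\chi$ be smooth, with $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. In $K_1$, the function $\psi$ tends to $0$ uniformly at the axis. So the fields $\chi(\psi/\delta)\sigma$ are smooth and solenoidal in $K_1$. Letting $\delta\to0$ we get $\DIV\sigma=0=v_t$ in $(0,1)\times K_1$.

For fixed $v$ and $\omega$ we have $x\to0$ as $r\to0$. So $\osc v=2$ in every neighbourhood of the origin, and Lemma \ref{lem:lam} provides a discontinuous solution. \qed

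\subsection{Self-similar collapse: proof of \ref{D2}}
We keep two variables $x$ and $y$, with exponents $p=p_{\min}<2$ and $q>p$. If $q<2$, then $1/p+1/q>1$ and \ref{D3} applies. So let $p<2\le q$. We construct a function $v$ for $t<0$ by prescribing its level curves $x=X(t,y,v)$. Below $\langle z\rangle=(1+z^2)^{1/2}$, and $\approx$ denotes two-sided bounds with constants depending on $p$ and $q$.\\

\noindent\underline{The profile.} Let
$$
n(z)=\langle z\rangle^{-q/p'},\qquad g=\frac4{p'}\,n-2\Big(1-\frac2q\Big)zn' .
$$
Choose an odd function $\pi\in C_c^\infty(\R)$ with $\pi'=g+1$ near $0$. Then $h=g-\pi'$ is smooth, even and bounded, and $h=-1$ near $0$. The function
$$
\Psi_0(z)=-q\,|z|^{q/p}\int_{|z|}^\infty h(\zeta)\,\zeta^{-1-q/p}\diff\zeta
$$
solves
\begin{equation}\label{eq:ode}
\frac1q\,z\Psi'-\frac1p\,\Psi=g-\pi' .
\end{equation}
Both $\Psi_0$ and $z\Psi_0'$ are bounded, and $\Psi_0=p+\mathrm{const}\cdot|z|^{q/p}$ near $0$. Hence $|\Psi_0-p|+|z\Psi_0'|\le C|z|^{q/p}$ on $\R$. For a large constant $C_1$, the function $\Psi=\Psi_0+C_1|z|^{q/p}$ is a $C^1$ solution to \eqref{eq:ode} with
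\begin{equation}\label{eq:profile}
\Psi\approx\langle z\rangle^{q/p},\qquad z\Psi'\ge0,\qquad|\Psi'|\le C\,\Psi/\langle z\rangle .
\end{equation}

\noindent\underline{The function.} For $t<0$, $y\in\R$ and $v\in(-1,1)$ put
$$
s=1-v^2,\qquad\theta=\frac{|t|}{s^2},\qquad z=\frac y{s\,\theta^{1/q}},\qquad X=v\,s\,\theta^{1/p}\Psi(z),\qquad E=\frac1{\theta\langle z\rangle^q}.
$$
We have $s\,\partial_sz=-(1-2/q)z$. Since $p<2\le q$, \eqref{eq:profile} gives
$$
X_v=\theta^{1/p}\Big[s\Psi+2v^2\Big(\Big(\frac2p-1\Big)\Psi+\Big(1-\frac2q\Big)z\Psi'\Big)\Big]\approx E^{-1/p}.
$$
Moreover $|X|\ge p\,|v|\,|t|^{1/p}s^{1-2/p}\to\infty$ as $v\to\pm1$, again because $p<2$. So the relation $x=X(t,y,v)$ defines a $C^1$ function $v(t,x,y)$ in $(-\infty,0)\times\R^2$. It satisfies $v_x=1/X_v$, $v_y=-X_yv_x$ and $v_t=-X_tv_x$. As $X_y=v\,\theta^{1/p-1/q}\Psi'$, we obtain
$$
v_x\approx E^{1/p},\qquad|v_y|\le C\theta^{-1/q}\langle z\rangle^{-1}=CE^{1/q}.
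$$

\noindent\underline{The flux.} Define the functions of $(t,y,v)$
$$
F=\theta^{-1/p'}n(z)=E^{1/p'},\qquad G=v\,\theta^{1/p+1/q-1}\pi(z).
$$
Differentiating, we find
\begin{gather*}
X_t=\frac vs\,\theta^{-1/p'}\Big(\frac1qz\Psi'-\frac1p\Psi\Big),\\
F_v=-\frac vs\,\theta^{-1/p'}g,\qquad G_y=\frac vs\,\theta^{-1/p'}\pi' .
\end{gather*}
Thus \eqref{eq:ode} gives $X_t+F_v+G_y=0$. We substitute $v=v(t,x,y)$ and put
$$
\sigma=(F,0)+G\,(-v_y,v_x).
$$
The field $(-v_y,v_x)$ is continuous and solenoidal, so in the sense of distributions
$$
\DIV\sigma=(F_v+G_y)\,v_x=-X_tv_x=v_t .
$$
Since $\pi$ has compact support, $|G|\le CE^{1-1/p-1/q}$. Therefore
$$
|\sigma_1|\le CE^{1/p'},\qquad|\sigma_2|\le CE^{1/q'},\qquad\sigma\cdot\nabla v=Fv_x\approx E,
$$
which is \eqref{eq:pair}. From the definitions, $|t|+|x|^p+|y|^q\le C/E$. As $1+1/p+1/q>1$, the function $E$ is integrable in $(-1,0)\times K_1$.

The function $v$ is continuous, takes all values in $(-1,1)$, and is invariant under the dilations $(t,x,y)\mapsto(\lambda t,\lambda^{1/p}x,\lambda^{1/q}y)$. So $\osc v=2$ in $(-r,0)\times K_r$ for every $r>0$. We apply Lemma \ref{lem:lam} in $(-1,0)\times K_1$ and continue the resulting solution past $t=0$. It is discontinuous at the origin. This completes the proof of Theorem \ref{thm:irr}. \qed

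\end{document}
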